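\documentclass[12pt,oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Local sets of the free field in three and more dimensions]{On the dimension of local sets of the Gaussian free field in three and more dimensions}
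\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The planar Gaussian free field has level lines: local sets given which the conditional mean of the field is a bounded function. We prove that there is no such object in any dimension $d\ge 3$, apart from polar sets. A non-polar local set with bounded boundary values must carry part of the field. If this part is a measure, then $d\le 5$ and the set has Hausdorff dimension exactly $1+\frac d2$, the exponent predicted by Werner for sign clusters. We also show that the smallest dimension of a non-thin local set is $\max\{d-2,1+\frac d2\}$, which closes the gap left by Sep\'ulveda for $d\ge 5$.
\end{abstract}

\maketitle

\section{Introduction}\label{section_intro}

This paper concerns the random sets along which the continuum Gaussian free field (GFF) has a strong Markov property. They are called local sets, and they are to the GFF what stopping times are to Brownian motion. Throughout, $d\ge 3$ and $D\subset\R^d$ is a bounded domain. For an open set $U\subset \R^d$, let $H(U)$ be the completion of $C_c^\infty(U)$ for the inner product $\langle v,w\rangle_\nabla:=\int\nabla v\cdot\nabla w$, and let $G_U$ be the Green's function of $-\Delta$ in $U$. The GFF in $U$ is the centered Gaussian distribution $\Gamma$ on $\R^d$ with
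\[
\E\big[(\Gamma,f)^2\big]=G_U(f,f):=\iint f(x)G_U(x,y)f(y)\,\mathrm{d}x\,\mathrm{d}y .
\]
From now on $\Gamma$ is the GFF in $D$. A random relatively closed set $A\subset D$, coupled with $\Gamma$, is a \emph{local set} if there is a random distribution $\Gamma_A$ such that:
\begin{itemize}
\item on $D\setminus A$, $\Gamma_A$ agrees with a harmonic function $h_A$ (we set $h_A:=0$ on $A$);
\item given $\cF_A:=\sigma(A,\Gamma_A)$, the field $\Gamma-\Gamma_A$ is a GFF in $D\setminus A$.
\end{itemize}
Thus $\Gamma_A$ is the conditional mean of the field, and $h_A$ encodes its boundary values on $A$. The set need not be connected or determined by $\Gamma$. A polar set (one of zero Newtonian capacity) reveals nothing about the field, so only non-polar sets are of interest.

Local sets were introduced by Schramm and Sheffield \cite{SS}; see \cite{WP} for an introduction. In the plane, two families with bounded $h_A$ are central.
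\begin{enumerate}
\item[(a)] \emph{Level lines}, for which $\Gamma_A=h_A$. The basic example is $\mathrm{SLE}_4$ \cite{SS}. Others are $\mathrm{CLE}_4$, in the coupling of Miller and Sheffield, and the two-valued sets. Their general theory is due to Aru, Sep\'ulveda and Werner \cite{ASW}.
\item[(b)] \emph{First passage sets} \cite{ALS}, for which $\Gamma_A-h_A$ is a positive measure on $A$.
\end{enumerate}

For $d\ge3$, progress has come mostly from the metric graph GFF of Lupu \cite{Lupu}, whose sign clusters have zero boundary values. Werner \cite{Werner} conjectured that for $d\in\{3,4,5\}$ these clusters have a scaling limit of dimension $1+\frac d2$. On $\Z^d$, Cai and Ding \cite{CD26} recently proved that the limit exists, and Drewitz, Pr\'evost and Rodriguez \cite{DPR} proved that the limiting clusters have Hausdorff and Minkowski dimension $1+\frac d2$. These results concern one particular construction, a counterpart of (b). They do not say whether there is a counterpart of (a), or whether another construction could give another dimension.

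\begin{question}\label{question_level}
For $d\ge 3$, is there a non-polar local set for which $\Gamma_A$ is a bounded function? Which dimensions are possible when $h_A$ is bounded and $\Gamma_A$ is a measure?
\end{question}

The closest work on general local sets is that of Sep\'ulveda \cite{Sep}. Let $[A]_n$ be the union of the closed dyadic cubes of side $2^{-n}$ that meet $A$. He calls $A$ \emph{thin} if, for every smooth bounded $f$,
\begin{equation}\label{def_thin}
(\Gamma,f\one_{[A]_n})\longrightarrow 0\quad\text{in probability as }n\to\infty .
\end{equation}
He proved that local sets of upper box-counting dimension less than $1+\frac d2$ are thin, and constructed non-thin local sets of dimension $\max\{d-1,1+\frac d2\}$. The two bounds agree only for $d\le4$.

\begin{question}\label{question_thin}
For $d\ge5$, what is the smallest dimension of a non-thin local set?
\end{question}

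We answer both questions. Call $p\in[1,\infty]$ \emph{admissible} if
\begin{equation}\label{def_admissible}
p>4\ \text{ when } d=3,\qquad p\ge \tfrac{4}{d-2}\ \text{ when } d\ge4 .
\end{equation}
So $p=\infty$ is always admissible, and $p=1$ is admissible for $d\ge6$. We write $\cH^s$ for the $s$-dimensional Hausdorff measure, and $\cH^g$ for the Hausdorff measure with gauge
\[
g(r):=r^{1+\frac d2}\sqrt{\ln(1/r)}.
\]

\begin{theorem}\label{theorem_main}
Let $d\ge3$ and let $A$ be a local set. Almost surely, the following hold for every open set $U\subset D$ such that $A\cap U$ is not polar.
\begin{enumerate}
\item There is no admissible $p$ for which $\Gamma_A\in L^p_{\loc}(U)$.
\item If $h_A\in L^p_{\loc}(U)$ for an admissible $p$, then $\cH^g(A\cap U)>0$.
\item If $\Gamma_A$ is a signed Radon measure on $U$, then $d\le 5$, and $\cH^{1+d/2}(A\cap K)<\infty$ for every compact $K\subset U$.
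\end{enumerate}
In particular, if $h_A$ is bounded on $U$ and $\Gamma_A$ is a signed Radon measure on $U$, then $d\in\{3,4,5\}$ and $A\cap U$ has Hausdorff dimension $1+\frac d2$.
\end{theorem}

\begin{remark}
(1) No moment assumption is made, and the bound on $h_A$ may be random. Hence level surfaces cannot occur even locally, or on an event of small probability.

\noindent(2) The theorem shows that the exponent $1+\frac d2$ and the critical dimension six are forced by the Markov property and the boundary values. It also confines the Hausdorff gauge to a window of width $\sqrt{\ln(1/r)}$. It is not a substitute for \cite{CD26,DPR}: we do not construct such sets, nor check that lattice clusters converge to local sets.

\noindent(3) Let $d=3$. Cai and Ding \cite{CD25} proved that the clusters of the Brownian loop soup of intensity $\frac12$ have, inside any ball, upper box-counting dimension less than $\frac52$. Their closures therefore have zero $\cH^g$-measure, and they are not polar since they contain Brownian loops. By Item (2) of the theorem, in no coupling can a local set with bounded $h_A$ coincide with such a closure in an open set that meets it.
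\end{remark}

Our second result shows that the exponents are sharp, and answers Question \ref{question_thin}.

\begin{theorem}\label{theorem_examples}
(1) Let $d\in\{3,4,5\}$ and $1\le p<\frac4{d-2}$. There is a non-polar local set with $\Gamma_A\in L^p_{\loc}(D)$ almost surely.

\noindent(2) Let $d\ge5$. There is a compact local set, determined by $\Gamma$, which is not thin and has upper box-counting dimension $\max\{d-2,1+\frac d2\}$.
\end{theorem}

\begin{remark}
(1) By the two theorems, non-polar local sets for which $\Gamma_A$ is a locally integrable function exist if and only if $d\le5$. The only pair $(d,p)$ that we leave undecided is $(3,4)$.

\noindent(2) The dimension in Item (2) cannot be lowered. For $d\le6$ this is the result of \cite{Sep} quoted above. For $d\ge 6$, a local set of dimension less than $d-2$ is polar. Then $\E[(\Gamma_A,f)^2]=\E[G_D(f,f)-G_{D\setminus A}(f,f)]=0$, so $A$ is independent of $\Gamma$. Since $A$ has zero volume, (\ref{def_thin}) follows.
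\end{remark}

We now describe the proof of Theorem \ref{theorem_main}. To each dyadic cube $Q$ of side $r$ we attach a standard Gaussian coefficient of $\Gamma$. Conditioning on $\cF_A$ lowers its variance by at least a constant times $r^{2-d}\capa(A\cap Q)$, and the conditional mean has to make up for this loss. For a single coefficient and in expectation, this is a standard tool in the planar theory (see e.g.\ \cite{ASW}). We need it pathwise, for many cubes at once, and this is Proposition \ref{prop_key}. Now a bounded function has coefficients of order $r^{\frac d2-1}$, which is enough only when $d=2$. For a measure, the sum of the coefficients is of order at most $r^{-1-\frac d2}$, and this is the source of the exponent $1+\frac d2$.

\textbf{Organization of the paper.} Section \ref{section_pre} collects facts from potential theory and defines the coefficients. Section \ref{section_key} proves Proposition \ref{prop_key}. Theorems \ref{theorem_main} and \ref{theorem_examples} are proved in Sections \ref{section_main} and \ref{section_examples} respectively.

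\textbf{Conventions on constants.} We write $C,c$ for positive constants whose values may change from line to line. They depend only on $d$, $D$ and the cutoff functions fixed below, unless a subscript or the text indicates otherwise.

\section{Preliminaries}\label{section_pre}

\textbf{Capacity.} Let $G:=G_{\R^d}$ and $I(\mu):=\iint G\,\mathrm{d}\mu\,\mathrm{d}\mu$. For compact $K$, let $\capa(K):=\sup\mu(K)^2/I(\mu)$, the supremum being over non-zero finite measures on $K$. A Borel set is polar if all its compact subsets have zero capacity. We use the following classical facts; see \cite{AG,Landkof} for (P1)--(P4) and \cite[Theorem 8.8]{Mattila} for (P5).
\begin{enumerate}
\item[(P1)] Capacity is monotone and subadditive, and a cube of side $r$ has capacity $Cr^{d-2}$. Countable unions of polar sets are polar.
\item[(P2)] If $\mu$ has compact support and $w\in H(\R^d)$ is continuous near this support, then $\int w\,\mathrm{d}\mu\le I(\mu)^{1/2}\|w\|_\nabla$.
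\item[(P3)] Sets of zero $\cH^{d-2}$-measure are polar, and compact sets of Hausdorff dimension larger than $d-2$ are not. Removing a relatively closed polar set from $U$ does not change $H(U)$.
\item[(P4)] If $K$ is compact, then $\sum_n2^{n(d-2)}\capa\big(K\cap\overline B(x,2^{-n})\big)=\infty$ for all $x\in K$ outside a polar set. This is Kellogg's theorem combined with Wiener's criterion.
\item[(P5)] (Frostman's lemma.) For $0<s\le d$, every compact $K$ carries a measure $\mu$ with $\mu(K)\ge c\cH^s_\infty(K)$ and $\mu(B(x,\rho))\le\rho^s$ for all $x$ and $\rho$. Here $\cH^s_\delta$ is the Hausdorff content defined by covers with sets of diameter at most $\delta$.
\end{enumerate}

\begin{lemma}\label{lemma_distance}
Let $A\subset D$ be relatively closed and $K\subset A$ compact. If $w\in H(D)$ is continuous in $D$ and $w\ge t>0$ on $K$, then
\[
\dist\big(w,H(D\setminus A)\big)^2\ge t^2\capa(K).
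\]
\end{lemma}
\begin{proof}
Let $\varphi\in C_c^\infty(D\setminus A)$. Then $w-\varphi\ge t$ on $K$, so (P2) gives $t\mu(K)\le I(\mu)^{1/2}\|w-\varphi\|_\nabla$ for every $\mu$ on $K$. It remains to optimize over $\mu$ and $\varphi$.
\end{proof}

\textbf{Dyadic cubes.} For $n\ge0$, let $\cQ_n$ be the set of cubes $Q=rz+[0,r]^d$ with $r=2^{-n}$ and $z\in\Z^d$. Let $Q^*$ be the open cube of side $3r$ concentric with $Q$. Reducing $z$ modulo $3$ splits $\cQ_n$ into $3^d$ \emph{classes}, and within a class the cubes $Q^*$ are disjoint. We call a dyadic cube $R$ \emph{interior} to an open set $U$ if $\overline{R^*}\subset U$. When $2^{-n}$ is at most the side of $R$, we set $\cQ_n(R):=\{Q\in\cQ_n:Q\subset R\}$. Note that $Q^*\subset R^*$ for these cubes.

\begin{lemma}\label{lemma_capacity_sum}
Let $K$ be a compact subset of a dyadic cube $R$.
\begin{enumerate}
\item If $\capa(K)>0$, then $\sum_{Q\in\cQ_n(R)}\capa(K\cap Q)\to\infty$ as $n\to\infty$.
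\item If $d-2<s\le d$ and $r=2^{-n}$, then $\sum_{Q\in\cQ_n(R)}\capa(K\cap Q)\ge c_s\,r^{d-2-s}\,\cH^s_{\sqrt d\,r}(K)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Take a probability measure $\mu$ on $K$ with $I(\mu)<\infty$. Assign each point of $R$ to one cube of $\cQ_n(R)$ containing it, and write $\mu=\sum_Q\mu_Q$ accordingly. Since $\mu_Q(Q)^2\le\capa(K\cap Q)I(\mu_Q)$, the Cauchy--Schwarz inequality gives
\[
1\le\sum\nolimits_Q\capa(K\cap Q)\cdot\sum\nolimits_QI(\mu_Q).
\]
The last sum is at most $\iint_{|x-y|\le\sqrt d\,2^{-n}}G\,\mathrm{d}\mu\,\mathrm{d}\mu$, which tends to zero.

(2) Let $\mu$ be the measure given by (P5) for $K\cap Q$. Summing over dyadic annuli, its potential is at most $C_sr^{s-d+2}$ on $Q$. Hence $I(\mu)\le C_sr^{s-d+2}\mu(Q)$, and $\capa(K\cap Q)\ge c_sr^{d-2-s}\cH^s_\infty(K\cap Q)$. We conclude by summing over $Q$, since $\cH^s_\infty$ and $\cH^s_{\sqrt d\,r}$ agree on subsets of $Q$.
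\end{proof}

\textbf{Coefficients of the field.} Fix $\eta\in C_c^\infty((-1,2)^d)$ with values in $[0,1]$ and equal to $1$ on a neighborhood of $[0,1]^d$. Let $a:=\|\eta\|_\nabla^{-1}$. For $Q=rz+[0,r]^d$, define
\[
\eta_Q(x):=\eta(r^{-1}x-z),\qquad u_Q:=a\,r^{1-\frac d2}\eta_Q .
\]
Within a class the functions $u_Q$ are orthonormal for $\langle\cdot,\cdot\rangle_\nabla$. Let $A$ be a local set, and let $\Pi$ be the orthogonal projection of $H(D)$ onto $H(D\setminus A)$. For $Q$ interior to $D$, we set
\begin{equation}\label{def_coefficients}
\xi_Q:=(\Gamma,-\Delta u_Q),\qquad m_Q:=(\Gamma_A,-\Delta u_Q),\qquad v_Q:=1-\|\Pi u_Q\|_\nabla^2 .
\end{equation}
These variables have the following properties.
\begin{itemize}
\item Within a class, the $\xi_Q$ are independent standard Gaussians.
\item Given $\cF_A$, the $\xi_Q$ are jointly Gaussian, with means $m_Q$ and covariances $\langle\Pi u_Q,\Pi u_{Q'}\rangle_\nabla$. In particular $\xi_Q$ has conditional variance $1-v_Q$.
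\item Since $v_Q=\dist(u_Q,H(D\setminus A))^2$, Lemma \ref{lemma_distance} gives
\begin{equation}\label{bound_v}
v_Q\ge a^2r^{2-d}\capa(A\cap Q).
\end{equation}
\end{itemize}
We also have $|\Delta u_Q|\le Cr^{-1-\frac d2}\one_{Q^*}$, and each point lies in at most $3^d$ of the cubes $Q^*$ of a given generation. Let $R$ be interior to $U\subset D$ and let $r=2^{-n}$. If $\Gamma_A$ is a signed Radon measure on $U$, it follows that
\begin{equation}\label{bound_m_measure}
\sum\nolimits_{Q\in\cQ_n(R)}|m_Q|\le Cr^{-1-\frac d2}\,|\Gamma_A|(R^*).
\end{equation}
If $\Gamma_A=f\in L^p_{\loc}(U)$ with $p\in[1,2]$, then H\"older's inequality gives
\begin{equation}\label{bound_m_function}
\sum\nolimits_{Q\in\cQ_n(R)}|m_Q|^p\le Cr^{p(\frac d2-1)-d}\int_{R^*}|f|^p .
\end{equation}

\section{Pathwise compensation of the lost variance}\label{section_key}

The next proposition contains two forms of the same principle. The first has the better dependence on $m_Q$, and the second has the smaller error term.

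\begin{proposition}\label{prop_key}
Let $R$ be a deterministic dyadic cube interior to $D$. All sums below are over $Q\in\cQ_n(R)$.
\begin{enumerate}
\item There are random variables $X_n(R)\ge0$ with $\E[X_n(R)^2]\le C$ such that
\begin{equation}\label{key_one}
c\sum v_Q\le\sum\min\{|m_Q|,m_Q^2\}+2^{\frac{nd}2}X_n(R).
\end{equation}
\item For every $t>0$,
\begin{equation}\label{key_two}
\PP\Big(\sum v_Q>2\sum m_Q^2+4\cdot3^d\,t\Big)\le3^de^{-t}.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\psi(x):=\sqrt{1+x^2}$ and let $Z$ be a standard Gaussian. For $s\in[0,1]$, put $\Psi(m,s):=\E[\psi(m+\sqrt sZ)]$. The function $\psi$ is even, with $|\psi'|\le1$ and $0<\psi''\le1$. Therefore
\[
\Psi(m,s)-\Psi(0,s)\le\min\{|m|,m^2\}.
\]
Moreover, $\psi''(x)$ decreases in $|x|$, so that
\[
\partial_s\Psi(0,s)=\tfrac12\E[\psi''(\sqrt sZ)]\ge\tfrac12\E[\psi''(Z)]=:c_0>0.
\]
Since $\E[\psi(\xi_Q)\mid\cF_A]=\Psi(m_Q,1-v_Q)$, these two bounds yield
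\begin{equation}\label{one_cube}
\E[\psi(\xi_Q)\mid\cF_A]-\E[\psi(Z)]\le\min\{|m_Q|,m_Q^2\}-c_0v_Q .
\end{equation}
Let $Y:=\sum\big(\psi(\xi_Q)-\E[\psi(Z)]\big)$. This sum has at most $2^{nd}$ terms, which are centered and independent within each class. Hence $\E[Y^2]\le C2^{nd}$. Summing (\ref{one_cube}) gives (\ref{key_one}) with $X_n(R):=2^{-nd/2}\,|\E[Y\mid\cF_A]|$, and $\E[X_n(R)^2]\le C$ by Jensen's inequality.

(2) Consider the cubes of $\cQ_n(R)$ in one class, and let $N$ be their number. Let $\xi$ and $m$ be the corresponding vectors in $\R^N$, and let $\mathrm{Id}-V$ be the conditional covariance matrix of $\xi$. Then $0\le V\le\mathrm{Id}$, and the diagonal entries of $V$ are the $v_Q$. A Gaussian integration gives
\[
\E\big[e^{-|\xi|^2/2}\mid\cF_A\big]=\det(2\,\mathrm{Id}-V)^{-\frac12}\exp\big(-\tfrac12m^{\top}(2\,\mathrm{Id}-V)^{-1}m\big).
\]
We have $\det(2\,\mathrm{Id}-V)\le2^Ne^{-\operatorname{tr}V/2}$ and $(2\,\mathrm{Id}-V)^{-1}\le\mathrm{Id}$. So the right-hand side is at least $2^{-N/2}\exp(\frac14\operatorname{tr}V-\frac12|m|^2)$. On the other hand, $\E[e^{-|\xi|^2/2}]=2^{-N/2}$. Consequently,
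\[
\E\Big[\exp\big(\tfrac14\operatorname{tr}V-\tfrac12|m|^2\big)\Big]\le1 .
\]
By Markov's inequality, $\PP(\operatorname{tr}V>2|m|^2+4t)\le e^{-t}$. A union bound over the classes gives (\ref{key_two}).
\end{proof}

By Fatou's lemma, almost surely
\begin{equation}\label{liminf_X}
\liminf_{n\to\infty}X_n(R)<\infty\quad\text{for every dyadic cube $R$ interior to $D$}.
\end{equation}

\section{Boundary values and dimension of local sets}\label{section_main}

We prove Theorem \ref{theorem_main} in three steps:
\begin{itemize}
\item Section \ref{subsection_measure} derives Item (3), and Item (1) for $d\ge4$, from (\ref{key_one}).
\item Section \ref{subsection_three} derives Item (1) for $d=3$ from (\ref{key_two}).
\item Section \ref{subsection_lower} deduces Item (2) from Item (1) and a removability lemma.
\end{itemize}
In each step the exceptional null event does not depend on $U$ or $p$.

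\subsection{Upper bounds on the size of a local set}\label{subsection_measure}

Suppose that $A\cap U$ is not polar. The dyadic cubes interior to $U$ cover $U$, so one of them, say $R$, satisfies $\capa(A\cap R)>0$. With $r=2^{-n}$, the bounds (\ref{bound_v}) and (\ref{key_one}) give, for every $p\in[1,2]$,
\begin{equation}\label{master}
c\sum_{Q\in\cQ_n(R)}\capa(A\cap Q)\le r^{d-2}\sum_{Q\in\cQ_n(R)}|m_Q|^p+r^{\frac d2-2}X_n(R).
\end{equation}
The left-hand side tends to infinity by Lemma \ref{lemma_capacity_sum}(1). When $d\ge4$, the last term is bounded along a subsequence, by (\ref{liminf_X}). So the first term on the right must be unbounded.

\textbf{When $d\in\{4,5\}$.} Take $p=\frac4{d-2}\in[1,2]$. If $\Gamma_A\in L^p_{\loc}(U)$, then this term is bounded by (\ref{bound_m_function}), a contradiction. Item (1) follows, because $L^p_{\loc}$ decreases with $p$.

\textbf{When $d\ge6$.} Take $p=1$. If $\Gamma_A$ is a signed Radon measure on $U$, then by (\ref{bound_m_measure}) this term is at most $Cr^{\frac d2-3}|\Gamma_A|(R^*)$, again a contradiction. This proves Items (1) and (3).

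It remains to prove Item (3) for $d\le5$. Here $s:=1+\frac d2>d-2$. Inequality (\ref{master}) holds for every dyadic cube $R$ interior to $U$. We apply it with $p=1$, multiply by $r^{s-d+2}$, and use Lemma \ref{lemma_capacity_sum}(2) and (\ref{bound_m_measure}). This gives
\[
c\,\cH^s_{\sqrt d\,r}(A\cap R)\le C|\Gamma_A|(R^*)+rX_n(R).
\]
Letting $n\to\infty$ along the subsequence from (\ref{liminf_X}), we obtain
\begin{equation}\label{hausdorff_upper}
\cH^{1+d/2}(A\cap R)\le C|\Gamma_A|(R^*)<\infty .
\end{equation}
Finitely many such cubes cover any compact $K\subset U$. \qed

\subsection{The three-dimensional case}\label{subsection_three}

When $d=3$, the error term in (\ref{master}) can exceed the left-hand side. We use (\ref{key_two}) instead, in small cubes around a well-chosen point.

For integers $k,j\ge1$, set
\[
\rho:=2^{-kj}\quad\text{and}\quad r:=2^{-(k+1)j}.
\]
At most $C2^{3kj}$ cubes of $\cQ_{kj}$ are interior to $D$. We apply (\ref{key_two}) to each of them with $t=j^2$. By the Borel--Cantelli lemma, almost surely, for every $k$, all sufficiently large $j$, and every $R\in\cQ_{kj}$ interior to $D$,
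\begin{equation}\label{uniform_key}
\sum_{Q\in\cQ_{(k+1)j}(R)}v_Q\le2\sum_{Q\in\cQ_{(k+1)j}(R)}m_Q^2+108j^2 .
\end{equation}

On this event, suppose that $A\cap U$ is not polar and that $\Gamma_A=f\in L^p_{\loc}(U)$ with $4<p<\infty$. Fix $k$ such that $k(1-\frac4p)\ge2$. For a locally integrable function $F$ on $\R^3$, one has $t^{-1}\int_{B(x,t)}|F|\to0$ as $t\to 0$ for all $x$ outside a set of zero $\cH^1$-measure \cite[Section 2.4.3]{EG}. By (P3), this exceptional set is polar. Applying (P4) to a non-polar compact subset of $A\cap U$, we find $x\in A\cap U$ such that
\begin{align}
&\int_{B(x,t)}|f|^p\le t&&\text{for all small }t>0,\label{good_point_one}\\
&\capa\big(A\cap\overline B(x,2^{-n})\big)\ge n^{-2}2^{-n}&&\text{for infinitely many }n.\label{good_point_two}
\end{align}

Take a large $n$ as in (\ref{good_point_two}) and let $j:=\lfloor n/k\rfloor$, so that $2^{-k}\rho\le2^{-n}\le\rho$. The ball $\overline B(x,2^{-n})$ is covered by at most $27$ cubes of $\cQ_{kj}$ that meet it. One of them, say $R$, satisfies $\capa(A\cap R)\ge c_kj^{-2}\rho$. Also $R^*\subset B(x,7\rho)$, so $R$ is interior to $U$ for large $n$. By (\ref{bound_v}) and subadditivity,
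\begin{equation}\label{lower_three}
\sum_{Q\in\cQ_{(k+1)j}(R)}v_Q\ge a^2r^{-1}\capa(A\cap R)\ge c_kj^{-2}2^j .
\end{equation}
Meanwhile, (\ref{bound_m_function}) with exponent $2$, H\"older's inequality and (\ref{good_point_one}) give
\begin{equation}\label{upper_three}
\sum_{Q\in\cQ_{(k+1)j}(R)}m_Q^2\le Cr^{-2}\int_{R^*}f^2\le Cr^{-2}\rho^{3(1-\frac2p)}\rho^{\frac2p}=C2^{2j}\rho^{1-\frac4p}\le C,
\end{equation}
where the last step uses the choice of $k$. For large $j$, (\ref{lower_three}) and (\ref{upper_three}) contradict (\ref{uniform_key}). This completes the proof of Item (1). \qed

\subsection{Lower bound on the Hausdorff measure}\label{subsection_lower}

The following lemma is a pathwise version of the thinness criterion of \cite{Sep}, with Hausdorff measure in place of box-counting. To handle cubes of different sizes we use the partition of unity of Harvey and Polking \cite{HP}.

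\begin{lemma}\label{lemma_removable}
Almost surely, for every open $U\subset D$ with $h_A\in L^1_{\loc}(U)$ and $\cH^g(A\cap U)=0$, we have $\Gamma_A=h_A$ as distributions on $U$.
\end{lemma}

Item (2) follows at once. Indeed, if $h_A\in L^p_{\loc}(U)$ and $\cH^g(A\cap U)=0$, then $\Gamma_A\in L^p_{\loc}(U)$, contrary to Item (1).

\begin{proof}[Proof of Lemma \ref{lemma_removable}]
For a dyadic cube $Q$ of side $r$, let
\[
\|\varphi\|_Q:=\max_{|\alpha|\le d+1}r^{|\alpha|}\|\partial^\alpha\varphi\|_\infty .
\]
We first claim that almost surely, for all large $n$ and all $Q\in\cQ_n$ meeting $D$,
\begin{equation}\label{regularity}
|(\Gamma_A,\varphi)|\le Cg(2^{-n})\|\varphi\|_Q,\qquad\forall\varphi\in C_c^\infty(Q^*).
\end{equation}
Let $\chi_Q$ be a smooth function with values in $[0,1]$, equal to $1$ on $Q^*$ and supported in the open concentric cube of side $5r$. For $k\in\Z^d$, let $e_k(x):=\exp(2\pi i\,k\cdot x/(5r))$. Any $\varphi\in C_c^\infty(Q^*)$ has a Fourier expansion $\varphi=\sum_kb_k\chi_Qe_k$, converging with all derivatives, in which $|b_k|\le C(1+|k|)^{-d-1}\|\varphi\|_Q$. Hence
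\[
|(\Gamma_A,\varphi)|\le C\|\varphi\|_QW_Q,\quad\text{where}\quad W_Q:=\sum_{k\in\Z^d}(1+|k|)^{-d-1}|(\Gamma_A,\chi_Qe_k)| .
\]
The real and imaginary parts of $(\Gamma,\chi_Qe_k)$ are centered Gaussians with variance at most $G(\chi_Q,\chi_Q)\le Cr^{d+2}$. Moreover, $(\Gamma_A,\chi_Qe_k)=\E[(\Gamma,\chi_Qe_k)\mid\cF_A]$. By the inequalities of Jensen and Minkowski,
\[
\E[W_Q^n]^{1/n}\le C\sqrt n\,r^{1+\frac d2}\le C_1g(r),\qquad r=2^{-n},\ n\ge1 .
\]
Thus $\PP(W_Q>2^{d+1}C_1g(r))\le2^{-(d+1)n}$, and (\ref{regularity}) follows from the Borel--Cantelli lemma.

Now let $f\in C_c^\infty(U)$ and $K:=A\cap\supp f$. This set is compact and $\cH^g(K)=0$. So for every small $\delta>0$ it is covered by finitely many distinct dyadic cubes $Q_1,\dots,Q_N$, each meeting $K$, with sides $\delta\ge r_1\ge\dots\ge r_N$ and $\sum_ig(r_i)\le\delta$. Define
\[
\varphi_i:=\eta_{Q_i}\prod_{j<i}(1-\eta_{Q_j}),\qquad\varphi:=\sum_i\varphi_i=1-\prod_i(1-\eta_{Q_i}).
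\]
Then $0\le\varphi\le1$, and $\varphi=1$ near $K$. Each point lies in at most $3^d$ cubes $Q_j^*$ of any given generation. Summing over generations, we get $\sum_{j\le i}|\partial^\beta\eta_{Q_j}|\le Cr_i^{-|\beta|}$ for $1\le|\beta|\le d+1$. By Leibniz's rule, $\|f\varphi_i\|_{Q_i}\le C_f$.

The function $f(1-\varphi)$ has compact support in $D\setminus A$, where $\Gamma_A=h_A$. Therefore, by (\ref{regularity}),
\[
\Big|(\Gamma_A,f)-\int h_Af\Big|\le\sum_i|(\Gamma_A,f\varphi_i)|+\int|h_Af|\varphi\le C_f\,\delta+\int_{\supp\varphi}|h_Af| .
\]
The volume of $\supp\varphi$ is at most $C\sum_ir_i^d\le C\delta$, and $h_Af$ is integrable. Letting $\delta\to0$ proves the lemma.
\end{proof}

The proof of Theorem \ref{theorem_main} is now complete.

\section{Construction of extremal local sets}\label{section_examples}

We turn to Theorem \ref{theorem_examples}. Recall that every deterministic compact set $S\subset D$ is a local set, and that $\Gamma_S$ and $\Gamma-\Gamma_S$ are independent centered Gaussian fields determined by $\Gamma$ (see \cite{WP}). All three fields extend by continuity in $L^2(\PP)$ to bounded measurable test functions. Since $G$ is locally integrable, for each of them
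\begin{equation}\label{small_volume}
\text{the pairing with $f$ has variance at most } C\|f\|_\infty^2\,\mathrm{vol}(\supp f).
\end{equation}
In this section, constants may depend on $S$.

\textbf{Proof of Item (1).} As $p<\frac4{d-2}$, we can choose $s$ with $d-2<s<d-p(\frac d2-1)$. Let $S\subset D$ be a product of self-similar Cantor sets, of total dimension $s$. It is not polar by (P3), and its $\epsilon$-neighborhood has volume at most $C\epsilon^{d-s}$.

Let $x\in D\setminus S$ and $t:=\dist(x,S\cup\partial D)$. By the mean value property, $h_S(x)$ is the average of $\Gamma_S$ over $B(x,t/2)$. It is thus a centered Gaussian with variance at most $Ct^{2-d}$, so $\E[|h_S(x)|^p]\le Ct^{-p(\frac d2-1)}$. By the choice of $s$, this bound is locally integrable in $D$. Hence $h_S\in L^p_{\loc}(D)$ almost surely. Finally, $s<1+\frac d2$ because $p\ge1$, so Lemma \ref{lemma_removable} gives $\Gamma_S=h_S$ on $D$. \qed

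\medskip

\textbf{Proof of Item (2).} We reveal the field on a deterministic set $S$ of the required dimension. Then we add isolated points close to $S$, at places where $h_S$ is positive on average. These points reveal nothing further, but the cubes that contain them carry a macroscopic amount of the field.

\emph{Step 1: the deterministic set.} Define
\[
E:=\Big\{\sum\nolimits_{k\ge1}\epsilon_k\ell_k:\epsilon_k\in\{0,1\}\Big\},\quad\text{where}\quad
\ell_k:=\begin{cases}4^{-k}&\text{if }d=5,\\ 2^{-k^2}&\text{if }d\ge6.\end{cases}
\]
Let $S\subset D$ be a scaled and translated copy of $[0,1]^{d-2}\times E\times\{0\}$, lying in a hyperplane $\{x_d=b\}$ with $b$ a dyadic rational. After a translation, which preserves $\cQ_n$ for large $n$, we may assume $b=0$.

When $d=5$, the set $E$ is self-similar of dimension $\frac12$. So $S$ has box-counting dimension $\frac72$, and $\cH^{7/2}_\infty(S)>0$.

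When $d\ge6$, the set $E$ has box-counting dimension $0$, so $S$ has box-counting dimension $d-2$. It is nevertheless not polar. To see this, let $\nu$ be the law of $\sum_k\epsilon_k\ell_k$ for independent fair bits $\epsilon_k$. Two points whose digits first differ at index $k$ are at distance at least $2^{-k^2-1}$. Integrating out the first $d-2$ coordinates, we see that the energy of the product of Lebesgue measure and $\nu$ is at most
\[
C\iint\big(1+\ln\tfrac1{|t-t'|}\big)\,\mathrm{d}\nu(t)\,\mathrm{d}\nu(t')\le C\sum_{k\ge1}2^{-k}k^2<\infty .
\]

From now on $n$ is large and $r=2^{-n}$. Let $\cB_n$ be the set of cubes of $\cQ_n$ that meet $S$ and lie in $\{0\le x_d\le r\}$. These cubes cover $S$. We have
\[
\sum\nolimits_{Q\in\cB_n}\capa(S\cap Q)\ge cr^{\frac d2-3}.
\]
For $d\ge6$ this holds because the sum is at least $\capa(S)>0$. For $d=5$ it follows from the bound $\capa(S\cap Q)\ge cr^{-1/2}\cH^{7/2}_\infty(S\cap Q)$ in the proof of Lemma \ref{lemma_capacity_sum}(2). Since each term is at most $Cr^{d-2}$, we deduce that
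\begin{equation}\label{sqrt_capacity}
r^2\sum\nolimits_{Q\in\cB_n}\capa(S\cap Q)^{\frac12}\ge c .
\end{equation}

\emph{Step 2: the local set.} For $Q\in\cB_n$, let $Q':=Q+(0,\dots,0,r)$ be the cube just above $Q$. Let $y_Q$ be the center of $Q'$, and let $Y_Q:=(\Gamma_S,\one_{Q'})$. Choose a deterministic sequence $n_1<n_2<\cdots$, with $n_1$ large, such that
\begin{equation}\label{lacunary}
2^{-n_j}\sum\nolimits_{i<j}|\cB_{n_i}|\longrightarrow0\quad\text{as }j\to\infty .
\end{equation}
We define
\[
A:=S\cup\bigcup_{j\ge1}\{y_Q:Q\in\cB_{n_j},\ Y_Q>0\}.
\]
The added points accumulate only on $S$, so $A$ is a compact subset of $D$. It is determined by $\Gamma_S$. Since $A\setminus S$ is countable, (P3) gives $H(D\setminus A)=H(D\setminus S)$. Hence $A$ is a local set, with $\Gamma_A=\Gamma_S$.

If $n'>n$ and $Q\in\cB_{n'}$, then $y_Q$ lies in the interior of the cube of $\cB_n$ that contains $Q$. So points of generations later than $n$ add no cube to $[S]_n$. As $|\cB_n|$ is non-decreasing, $[A]_n$ consists of at most $Cn|\cB_n|$ cubes. Thus $A$ and $S$ have the same upper box-counting dimension, namely $\max\{d-2,1+\frac d2\}$.

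\emph{Step 3: the set is not thin.} Let $n=n_j$. We split $(\Gamma,\one_{[A]_n})$ into four terms.
\begin{enumerate}
\item[(i)] The term $(\Gamma,\one_{[S]_n})$. It tends to $0$ in $L^2$ by (\ref{small_volume}).
\item[(ii)] The sum of $(\Gamma,\one_Q)$ over the cubes that belong to $[A]_n$ only because of points of generations $n_i<n$. These cubes are chosen from a deterministic family of size at most $2^d\sum_{i<j}|\cB_{n_i}|$. Each $(\Gamma,\one_Q)$ has $L^2$ norm at most $Cr$, so this term tends to $0$ in $L^2$ by (\ref{lacunary}).
\item[(iii)] The term $\sum_{Q\in\cB_n}(\Gamma-\Gamma_S,\one_{Q'})\one_{Y_Q>0}$. Given $\Gamma_S$, it is centered, with variance at most $Cr$ by (\ref{small_volume}).
\item[(iv)] The term $M_n:=\sum_{Q\in\cB_n}\max\{Y_Q,0\}$.
\end{enumerate}
It suffices to show that $M_n$ does not tend to $0$ in probability.

Let $\sigma_Q^2$ be the variance of $Y_Q$, and let $w:=G_D\one_{Q'}\in H(D)$. Then
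\[
\sigma_Q^2=G_D(\one_{Q'},\one_{Q'})-G_{D\setminus S}(\one_{Q'},\one_{Q'})=\dist\big(w,H(D\setminus S)\big)^2 .
\]
The function $w$ is continuous in $D$. Since $G-G_D$ is bounded near $S\times S$, we have $w\ge cr^2$ on $Q$ for large $n$. By Lemma \ref{lemma_distance}, $\sigma_Q\ge cr^2\capa(S\cap Q)^{1/2}$. Together with (\ref{sqrt_capacity}), this gives
\[
\Sigma_n:=\sum\nolimits_{Q\in\cB_n}\sigma_Q\ge c .
\]
Now $\E[M_n]=\Sigma_n/\sqrt{2\pi}$, and $\E[M_n^2]\le\Sigma_n^2$ by Minkowski's inequality. The Paley--Zygmund inequality yields
\[
\PP\Big(M_n\ge\frac{\Sigma_n}{2\sqrt{2\pi}}\Big)\ge\frac1{8\pi}.
\]
Therefore (\ref{def_thin}) fails for any $f$ that equals $1$ near $A$. This completes the proof of Theorem \ref{theorem_examples}. \qed

\end{document}
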